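# The differential signature and higher Nash blowups detect singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a normal point of a variety is smooth if and only if its differential signature is 1, in every characteristic. We also prove the higher-order Nobile theorem for all orders and dimensions. Both proofs use Yasuda's flat limits of infinitesimal neighbourhoods, taken along discrete valuations. We then show that a normal D-simple complex $\mathbb Q$-Gorenstein singularity is klt, and that in positive characteristic the differential signature need not exist as a limit.

## 1. Introduction

Let $X$ be an integral variety of dimension $d\ge1$ over an algebraically closed field $k$. Put
$$N_n=\binom{n+d}{d},\qquad M_n=\frac{nN_n}{d+1}.$$
Let $(R,\mathfrak m)$ be the local ring of a closed point, and $D^n(R)$ the module of differential operators of order at most $n$. Define
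$$\mathfrak m^{\langle n+1\rangle}=\{f\in R: D^n(R)f\subseteq\mathfrak m\},\qquad a_n(R)=\dim_k R/\mathfrak m^{\langle n+1\rangle}.$$
Then $a_n(R)$ is the largest rank of a free summand of the $n$-th module of principal parts [BJN, Prop. 4.15]. Brenner, Jeffries and Núñez-Betancourt introduced the *differential signature*
$$s^{\rm diff}(R)=\limsup_{n\to\infty} a_n(R)/N_n\in[0,1]$$
as a characteristic-free analogue of the F-signature.

### Previous results

The F-signature equals 1 exactly for regular rings [HL], is positive exactly for strongly F-regular rings [AL], and exists as a limit [Tu]. For $s^{\rm diff}$ the following was known.

* Regular rings have $s^{\rm diff}=1$ [BJN]. To my knowledge the converse for normal rings was open.
* If $s^{\rm diff}(R)>0$, then $R$ is *D-simple*: no nonzero proper ideal is stable under all differential operators [BJN]. In characteristic zero, positivity implies log terminality if $R$ has dense F-pure type and finitely generated anticanonical cover [BJN]. Mallory [Ma] showed that if the cone over a smooth variety, embedded by a multiple of its canonical class, is D-simple, then the variety is Fano. His conjecture that D-simple singularities of lc type are of klt type is recorded as open by Kim [Ki], who proves a result for families with a dense set of fibres of klt type.
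* The limit exists if the associated graded ring of $D(R)$ is finitely generated [BJN], and for certain semigroup rings [MW]. The general case is left open in [BJN].

Yasuda's $n$-th Nash blowup $\pi_n:\mathrm{Nash}_n(X)\to X$ parametrizes the $n$-th infinitesimal neighbourhoods of smooth points and their limits [Ya]. His paper asks whether it resolves singularities. The *higher Nobile problem*, raised later, asks whether $\pi_n$ can be an isomorphism over a singular point.

For $n=1$ it cannot, in characteristic zero [No] and for normal $X$ [DN]. For $n>1$ this was known for normal toric varieties [D1], normal hypersurfaces [D2, DN], toric curves [CDG] and tame finite quotients [DN]. Saoji [Sa] recently proved it for cones, and for $n=2$ in characteristic zero.

### New results

**Theorem A.** *Let $X$ be normal, in any characteristic, and let $x$ be a singular closed point. There is $\varepsilon>0$ such that*
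$$a_n(\mathcal O_{X,x})\le(1-\varepsilon)N_n\quad\text{for all }n\ge1.$$
*Hence a normal point has differential signature $1$ if and only if it is smooth.*

**Theorem B.** *Suppose that $\operatorname{char}k=0$ or that $X$ is normal. If $\pi_n$ is an isomorphism over a neighbourhood of a closed point $x$ for one $n\ge1$, then $X$ is smooth at $x$.*

Neither hypothesis can be dropped. In characteristic zero the cusp $k[t^2,t^3]$ has $a_n=n$ for $n\ge1$. In characteristics 2 and 3 all its higher Nash blowups are trivial [Ya].

**Theorem C.** *Let $X$ be a normal complex variety with $K_X$ $\mathbb Q$-Cartier. If $\mathcal O_{X,x}$ is D-simple, in particular if $s^{\rm diff}(\mathcal O_{X,x})>0$, then $X$ is klt at $x$.*

This proves the $\mathbb Q$-Gorenstein case of Mallory's conjecture, without its log canonical hypothesis.

**Theorem D.** *Let $\operatorname{char}k=p>216$. At the origin of the normal threefold $xy=zw(z^2-w^2)$,*
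$$\liminf_n \frac{a_n}{N_n}\le\frac{864}{p^2}<\frac1{54}\le\limsup_n\frac{a_n}{N_n}.$$

I do not settle the existence of the limit in characteristic zero, or Mallory's conjecture when $K_X$ is not $\mathbb Q$-Cartier.

### Method

Yasuda studies a curve by extending the family of infinitesimal neighbourhoods flatly over its normalization and reading the limit from a numerical monoid. We take the same flat extension over a discrete valuation ring of $k(X)$, in any dimension. The monoid is replaced by a subadditive function on $\mathbb N^d$, similar to a Chebyshev transform [WN].

Comparing orders $n$ and $2n$ reduces Theorem B to $n=1$, a reduction Saoji also makes in his cases. Comparing ordinary and Frobenius neighbourhoods gives Theorem A. Theorems C and D are proved separately, using principal symbols.

## 2. Limits of infinitesimal neighbourhoods

Let $K=k(X)$, and let $u_1,\dots,u_d$ be a separating transcendence basis. Taylor expansion is a ring homomorphism
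$$\tau:K\to K[[T_1,\dots,T_d]],\qquad \tau f=\sum_\alpha\partial^{(\alpha)}(f)\,T^\alpha,\qquad \tau u_i=u_i+T_i.$$
Let $R$ be essentially of finite type over $k$ with fraction field $K$. Write $P_n(R)$ for the $R$-span of $\tau(R)$ in $K[T]/(T)^{n+1}$. This is the algebra of principal parts modulo torsion, and its $R$-dual is $D^n(R)$. By [Ya, §1.4], $\pi_n$ is an isomorphism near $x$ if and only if $P_n(\mathcal O_{X,x})$ is free.

### Wronskians

Let $\Lambda$ be the simplex $\Delta_n=\{|\alpha|\le n\}$ or, when $\operatorname{char}k=p$ and $q=p^e$, the cube $\square_q=\{0,\dots,q-1\}^d$. For a tuple $f$ of $|\Lambda|$ elements of $R$, put
$$W_\Lambda(f)=\det(\partial^{(\alpha)}f_i)_{\alpha\in\Lambda,\,i},\qquad M_\Lambda=\frac1d\sum_{\alpha\in\Lambda}|\alpha|,\qquad du=du_1\wedge\dots\wedge du_d.$$
We abbreviate the subscript $\Delta_n$ to $n$. This agrees with the earlier definition of $M_n$.

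The pluricanonical form $W_\Lambda(f)\,du^{\otimes M_\Lambda}$ is independent of $u$. Indeed, changing $u$ acts on $K[T]/(T^\alpha:\alpha\notin\Lambda)$ by an algebra automorphism whose linear part is the Jacobian matrix. Its determinant can be computed on the associated graded algebra, so it is a character of $GL_d$ evaluated at that matrix. Scalar matrices show that the character is $\det^{M_\Lambda}$.

If $R$ is normal, put $K_0=\operatorname{div}(du)$. For $W_\Lambda(f)\ne0$ define the Weil divisor
$$\mathcal W_\Lambda(f)=\operatorname{div}W_\Lambda(f)+M_\Lambda K_0$$
on $\operatorname{Spec}R$. Computing in étale coordinates at each height one prime shows that it is effective. The same computation shows that $\mathcal W_n(f)$ is the divisor of the cokernel of $(\tau f_i):R^{N_n}\to P_n(R)$.

### Leading terms

Let $V\supseteq R$ be a discrete valuation ring of $K$, with valuation $v$. Let $\mathcal A_V\subseteq K[[T]]$ be the $V$-span of $\tau(R)$. It is a $V$-algebra. Its truncation $VP_n(R)$ is a $V$-lattice in $K[T]/(T)^{n+1}$, and is the coordinate ring of Yasuda's flat family over $V$.

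Order monomials by degree and then lexicographically. The *leading term* of a series is its smallest term. Define
$$w_v(\alpha)=\min\{v(\gamma):\gamma T^\alpha\text{ is the leading term of an element of }\mathcal A_V\}.$$
The minimum exists because the truncations are lattices.

**Lemma 2.1.** *We have $w_v(0)=0$ and $w_v(\alpha+\beta)\le w_v(\alpha)+w_v(\beta)$. If $F_\alpha\in\mathcal A_V$ attains $w_v(\alpha)$, then $(F_\alpha)_{|\alpha|\le n}$ gives a basis of $VP_n(R)$. Consequently*
$$\min_f v(W_n(f))=\sum_{|\alpha|\le n}w_v(\alpha),$$
*and the minimum is attained exactly when the $\tau f_i$ form a basis of $VP_n(R)$.*

*Proof.* Constant terms lie in $V$, and leading terms multiply. The $F_\alpha$ generate by successive cancellation of leading terms, and their coefficient matrix is triangular. By Nakayama's lemma, some $\tau f_i$ also form a basis. ∎

**Lemma 2.2.** *Let $w:\mathbb N^d\to\mathbb R$ be subadditive, and put $S_n=\sum_{|\alpha|\le n}w(\alpha)$. Then*
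$$\frac{S_{m+n}}{N_{m+n}}\le\frac{S_m}{N_m}+\frac{S_n}{N_n}.$$
*Equality forces $w(\beta+\gamma)=w(\beta)+w(\gamma)$ for all $\beta\in\Delta_m$ and $\gamma\in\Delta_n$.*

*Proof.* For such $\beta,\gamma$, put $\beta_0=m-|\beta|$, $\gamma_0=n-|\gamma|$ and
$$\rho(\beta,\gamma)=\prod_{i=0}^d\binom{\beta_i+\gamma_i}{\beta_i}>0.$$
For fixed $\beta$, the sum over $\gamma$ is the coefficient of $z^n$ in $(1-z)^{-m-d-1}$, which is independent of $\beta$. The symmetric statement holds for fixed $\gamma$. For fixed $\beta+\gamma\in\Delta_{m+n}$, the sum is $\binom{m+n}{m}$ by Vandermonde's identity.

Normalize $\rho$ to a probability measure. Then $\beta$, $\gamma$ and $\beta+\gamma$ are each uniformly distributed on their simplices. Take expectations in $w(\beta+\gamma)\le w(\beta)+w(\gamma)$. ∎

We also use the following *general choice principle*. Suppose finitely many vectors span $K^r$, and finitely many rings $V$ are given. Then $r$ general $k$-linear combinations of the vectors form a basis of their $V$-span for each $V$. For one $V$, this asks that a nonzero polynomial over its residue field not vanish. That is a dense open condition on $k$-points, since $k$ is infinite.

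## 3. Proof of Theorem B

Let $R=\mathcal O_{X,x}$, with normalization $R'$. By hypothesis $P=P_n(R)$ is free. Choose $f_i\in R$ such that the $\tau f_i$ form a basis.

**Step 1. If $V$ is the localization of $R'$ at a height one prime, then $VP=P_n(V)$.**

This is clear if $R$ is normal, so assume $\operatorname{char}k=0$. Take the $u_i$ to be étale coordinates for $V$. Then $P_n(V)=V[T]/(T)^{n+1}$.

Choose $c\neq0$ with $cR'\subseteq R$. Let $\delta\in D^n(R)$ have order $n$ symbol $\sigma\in K[\xi_1,\dots,\xi_d]$. For every $l$, the operator $\delta^l\circ c$ preserves $R'$, and hence its localization $V$. So $c\sigma^l\in V[\xi]$ for all $l$, and Gauss's lemma gives $\sigma\in V[\xi]$.

Thus $T_i^n$ pairs into $V$ with every element of $D^n(R)$. Since $P$ is free, $VP$ is the dual lattice of $VD^n(R)$. Therefore $\mathcal A_V$ contains an element congruent to $T_i^n$ modulo $(T)^{n+1}$.

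Consider $\nabla_i=\partial/\partial T_i-\partial/\partial u_i$, where the second derivation acts on coefficients. It kills $\tau(K)$ and preserves $V$, so it preserves $\mathcal A_V$. Applying it $n-1$ times gives an element congruent to $n!\,T_i$ modulo $(T)^2$. These elements generate the $V$-algebra $V[T]/(T)^{n+1}$, which proves Step 1.

**Step 2. Linearity.**

By Step 1, $\operatorname{div}W_n(f)=-M_nK_0$ on $\operatorname{Spec}R'$. For each tuple $h$ in $R$ with $W_{2n}(h)\ne0$, we have $\operatorname{div}W_{2n}(h)\ge-M_{2n}K_0$. Hence
$$W_{2n}(h)^{M_n}/W_n(f)^{M_{2n}}\in R'.$$

Now let $V$ be a discrete valuation ring of $K$ dominating $R$. It contains $R'$. By Lemma 2.1, the sums for $w_v$ satisfy $S_{2n}/M_{2n}\ge S_n/M_n$. Equivalently,
$$S_{2n}/N_{2n}\ge2S_n/N_n.$$
So equality holds in Lemma 2.2, and $w_v(\alpha)=\sum_i\alpha_iw_v(e_i)$ for $|\alpha|\le n$. By Lemma 2.1, the monomials of degree at most $n$ in $F_{e_1},\dots,F_{e_d}$ form a basis of $VP=V\otimes_RP$.

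**Step 3. Reduction to order one.**

Write $P=R\oplus J$, where $J$ is the ideal of elements with zero constant term. By Step 2, $V\otimes_R J/J^2$ is generated by $d$ elements. Since $V$ dominates $R$, the same holds for $J/J^2$. This module has rank $d$, so it is free.

It is also a quotient of $\Omega_{R/k}$, which has rank $d$. Hence $\Omega_{R/k}$ modulo torsion is free, and $\pi_1$ is an isomorphism near $x$. The case $n=1$ of the theorem ([No] in characteristic zero, [DN] for normal $X$) shows that $x$ is smooth. ∎

## 4. Proof of Theorem A

Let $Z$ be an irreducible component of the singular locus containing $x$. In this section $(R,\mathfrak m)=\mathcal O_{X,Z}$. It is normal of dimension $c\ge2$, and its closed point is its only singular point.

Let $a_n(R)$ be the largest rank of a free summand of $P_n(R)$. Free summands localize, so $a_n(\mathcal O_{X,x})\le a_n(R)$. It suffices to bound $a_n(R)$. Choose the $u_i$ in $R$.

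### 4.1. Multiplicities of Wronskians

For a Weil divisor put $\operatorname{mult}(\sum n_{\mathfrak p}[\mathfrak p])=\sum n_{\mathfrak p}\,e(R/\mathfrak p)$, where $e$ is Hilbert–Samuel multiplicity. By Rees's theorem on degree functions [Re], there are finitely many discrete valuations $v$ dominating $R$, and positive integers $e_v$, such that
$$\operatorname{mult}(\operatorname{div}g)=\sum_ve_v\,v(g)\qquad(g\in K^\times).$$
From now on $v$ ranges over these valuations. Put
$$\kappa=\operatorname{mult}K_0,\qquad w(\alpha)=\sum_ve_vw_v(\alpha)+\frac{\kappa|\alpha|}{d}.$$
The function $w$ is subadditive. Lemma 2.1 and the general choice principle give
$$t_n(R):=\min_f\operatorname{mult}\mathcal W_n(f)=\sum_{|\alpha|\le n}w(\alpha)\ge0.$$
By Lemma 2.2 and Fekete's lemma,
$$\theta(R):=\lim_{n\to\infty}t_n/M_n=\inf_{n\ge1}t_n/M_n.\tag{1}$$

**Proposition 4.1.** *There is $0\ne g\in R$ such that $t_n\le n\,(N_n-a_n(R))\operatorname{mult}(\operatorname{div}g)$ for all $n$.*

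**Proposition 4.2.** *$\theta(R)>0$.*

Together these give $\operatorname{mult}(\operatorname{div}g)>0$ and
$$1-\frac{a_n(R)}{N_n}\ge\frac{\theta(R)}{(d+1)\operatorname{mult}(\operatorname{div}g)}>0\qquad(n\ge1),$$
which is Theorem A.

### 4.2. Proof of Proposition 4.1

We first find $0\ne g\in R$ with $\tau(R)\subseteq R[[T/g]]$, by Eisenstein's argument. The ring $R$ is a localization of a finitely generated $k$-algebra. Each generator $y$ satisfies a polynomial equation $H(u,y)=0$ with $\eta=H_y(u,y)\neq0$. In $H(u+T,\tau y)=0$, substitute $T=\eta^2S$ and $\tau y=y+\eta Y$, and divide by $\eta^2$. The resulting equation has coefficients in $R$, no constant term, and coefficient 1 on $Y$. Hence $Y\in R[[S]]$. Let $g$ be the product of the elements $\eta^2$.

Write $P=P_n(R)$ and $D=D^n(R)$. Since $T_i=\tau u_i-u_i$, we have $R[T]/(T)^{n+1}\subseteq P$. Also $g^n\partial^{(\alpha)}\in D$ for $|\alpha|\le n$. So for each $v$,
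$$VP\subseteq(VD)^*\subseteq g^{-n}VP.$$
A free summand of $P$ contributes nothing to $(VD)^*/VP$. This quotient is therefore generated by $N_n-a_n(R)$ elements, and its length is at most $n(N_n-a_n(R))v(g)$.

Choose $f_j\in R$ and $\delta_i\in D$ giving bases of $VP$ and $VD$ for all $v$. That length is then $v(\det(\delta_if_j))$. The matrix $(\delta_if_j)$ is a composite $R^{N_n}\to P\to R^{N_n}$, so
$$\operatorname{div}\det(\delta_if_j)\ge\mathcal W_n(f).$$
Take multiplicities and apply Rees's formula. ∎

### 4.3. A bound on numbers of generators

Write $\mu(Q)$ for the minimal number of generators of $Q$.

**Lemma 4.3.** *Let $(A,\mathfrak n)$ be a Noetherian local ring with infinite residue field and embedding dimension at most $b$. Let $Q$ be a finite module of dimension $s\ge1$, with $H^0_{\mathfrak n}(Q)=0$ and $\mathfrak n^hH^i_{\mathfrak n}(Q)=0$ for $i<s$. Then $\mu(Q)\le C(b,h,s)\,e(Q)$.*

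*Proof.* If $s=1$, then $Q$ is Cohen–Macaulay and $\mu(Q)\le e(Q)$.

Let $s\ge2$, and let $Q'$ be the module of sections of $Q$ on the punctured spectrum. Then $Q'/Q=H^1_{\mathfrak n}(Q)$ has finite length. So $Q'$ is finite, has depth at least 2, and has the same multiplicity and the same local cohomology in degrees $\ge2$ as $Q$.

Let $y\in\mathfrak n$ be superficial for $Q'$. Then $Q'/yQ'$ has multiplicity $e(Q)$ and satisfies the hypotheses with $(2h,s-1)$. By induction, $\mu(Q')\le C(b,2h,s-1)e(Q)$. Finally $\mathfrak n^{h+1}Q'\subseteq\mathfrak nQ$, so
$$\mu(Q)\le\operatorname{length}(Q'/\mathfrak n^{h+1}Q')\le\binom{b+h}{b}\mu(Q').\qquad∎$$

Since $R$ is regular on its punctured spectrum, we can fix $h$ with $\mathfrak m^hH^i_{\mathfrak m}(R)=0$ for $i<c$. We may also assume that $X$ is closed in $\mathbb A^b$.

### 4.4. Proof of Proposition 4.2 in characteristic $p$

We prove that the Hilbert–Kunz multiplicity satisfies
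$$e_{HK}(R)\le1+C'\,\theta(R),\tag{2}$$
where $C'>0$ depends only on $b,h,c,d$. Let $q=p^e$ and $\mathbf 1=(1,\dots,1)$.

**Step 1. We have $w(j\mathbf 1)\ge0$ for all $j\ge0$.**

Write $f\in R$ as $\sum_{\beta\in\square_q}\gamma_\beta^q\,u^\beta$ with $\gamma_\beta\in K$, and put $\omega=(q-1)\mathbf 1$. Then $\partial^{(\omega)}f=\gamma_\omega^q$. The $e$-th Cartier operator sends $f\,du$ to $\gamma_\omega\,du$, and it preserves regular forms on the smooth locus. Hence, whenever $\partial^{(\omega)}f\ne0$,
$$\operatorname{div}(\partial^{(\omega)}f)+qK_0\ge0.$$

Let $\mathfrak b$ be the fractional ideal generated by $\partial^{(\omega)}(R)$. It is finitely generated because $R$ is finite over $R^q$. The $T^\omega$-coefficient of any element of $\mathcal A_V$ lies in $V\mathfrak b$. So a general $f$ satisfies $v(\partial^{(\omega)}f)=v(\mathfrak b)\le w_v(\omega)$ for every $v$. Taking multiplicities gives
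$$w((q-1)\mathbf 1)\ge-\kappa.$$

For $j\ge1$, write $q-1=lj+r$ with $0\le r<j$. Subadditivity gives $l\,w(j\mathbf 1)+w(r\mathbf 1)\ge-\kappa$. Divide by $l$ and let $q\to\infty$.

**Step 2. We have $\sum_{\alpha\in\square_q}w(\alpha)\le t_{d(q-1)}$.**

The cube lies in $\Delta_{d(q-1)}$, and its complement there is invariant under the cyclic shift $\sigma$ of the coordinates. By Step 1,
$$\sum_{i=0}^{d-1}w(\sigma^i\alpha)\ge w(|\alpha|\mathbf 1)\ge0.$$
So the sum of $w$ over the complement is nonnegative.

**Step 3. Generators of $F^e_*R$.**

Let $f$ consist of $q^d$ general $k$-linear combinations of generators of $R$ over $R^q$. For each $v$, the $\tau f_i$ form a basis of the image of $\mathcal A_V$ in $K[T]/(T_1^q,\dots,T_d^q)$. That image contains the triangular family $(F_\alpha)_{\alpha\in\square_q}$. Hence $v(W_{\square_q}(f))\le\sum_{\square_q}w_v(\alpha)$, and Step 2 gives
$$\operatorname{mult}\mathcal W_{\square_q}(f)\le t_{d(q-1)}.$$

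The $f_i$ define an exact sequence
$$0\to R^{\oplus q^d}\to F^e_*R\to Q\to0$$
with $Q$ torsion. At a height one prime $\mathfrak p$, take étale coordinates $y$ and write $f_i=\sum_{\beta\in\square_q}\gamma_{i\beta}^q\,y^\beta$ with $\gamma_{i\beta}\in R_{\mathfrak p}$. The matrix $(\partial_y^{(\alpha)}y^\beta)$ is unitriangular, so the Wronskian in these coordinates is $\det(\gamma_{i\beta})^q$. Thus the coefficient of $\mathcal W_{\square_q}(f)$ at $\mathfrak p$ is $q\cdot\operatorname{length}Q_{\mathfrak p}$.

By the depth lemma, all associated primes of $Q$ have height one. If $Q\ne0$, it therefore has dimension $c-1$, positive depth, and
$$e(Q)\le t_{d(q-1)}/q.$$
For $i<c$, the ideal $\mathfrak m^h$ kills both $H^i_{\mathfrak m}(R)$ and $H^i_{\mathfrak m}(F^e_*R)$. So $\mathfrak m^{2h}$ kills $H^i_{\mathfrak m}(Q)$ for $i<c-1$. Lemma 4.3 yields
$$\frac{\mu(F^e_*R)}{q^d}\le1+C(b,2h,c-1)\,\frac{t_{d(q-1)}}{q^{d+1}}.$$

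The residue field of $R$ has transcendence degree $d-c$ over $k$. The left side therefore equals $\operatorname{length}(R/\mathfrak m^{[q]})/q^c$, which tends to $e_{HK}(R)$. By (1), the last fraction tends to $\theta(R)d^{d+1}/(d+1)!$. This proves (2).

Aberbach and Enescu [AE] proved that there is $\gamma_c>0$, depending only on $c$, such that every nonregular formally unmixed local ring of dimension $c\ge 2$ and prime characteristic has $e_{HK}\ge1+\gamma_c$. Our $R$ is excellent and normal, so this applies. We obtain
$$\theta(R)\ge\gamma_c/C'.\tag{3}$$
This bound depends only on $b,h,c,d$, and not on $p$.

### 4.5. Proof of Proposition 4.2 in characteristic zero

Fix $n$ and a tuple $f$ attaining $t_n(R)$. Write $\mathcal W_n(f)=\sum n_jB_j$. Spread out $Z\subseteq X\subseteq\mathbb A^b$, the functions $u_i,f_i$ and the prime divisors $B_j$ over a finitely generated $\mathbb Z$-subalgebra of $k$. After shrinking the base, each geometric closed fibre, indexed by $s$, has the following properties.

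1. $X_s$ is a normal variety of dimension $d$, and $Z_s$ is an irreducible component of its singular locus, of codimension $c$. Put $R_s=\mathcal O_{X_s,Z_s}$.
2. On $\operatorname{Spec}R_s$ we have $\mathcal W_n(f_s)=\sum n_jB_{j,s}$, with the same multiplicity as $\mathcal W_n(f)$. For the multiplicity, apply generic flatness to the normal cones of $Z$ in the $B_j$.
3. $\mathfrak m_s^h$ kills $H^i_{\mathfrak m_s}(R_s)$ for $i<c$. By local duality, this says that the $h$-th power of the ideal of $Z_s$ kills $\mathcal Ext^j(\mathcal O_{X_s},\mathcal O_{\mathbb A^b_s})$, for $j>b-d$, at the generic point of $Z_s$. These finitely many sheaves commute with general base change, by generic freeness.

Applying (1) and (3) to $R_s$ gives
$$t_n(R)\ge t_n(R_s)\ge M_n\gamma_c/C'.$$
The fibre may depend on $n$, but $b,h,c,d$ do not. Hence (3) holds for $R$. This completes the proofs of Proposition 4.2 and Theorem A. ∎

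## 5. Proof of Theorem C

We may assume that $X$ is affine. We use two published results.

* **Dlt modification** ([OX]; [Ko, §1.4]). There is a projective birational morphism $\pi:Y\to X$, with $Y$ $\mathbb Q$-factorial, such that $(Y,E)$ is dlt and $K_Y+E$ is $\pi$-nef. Here $E=\sum E_i$ is the reduced exceptional divisor.
* **Campana–Păun** [CP, Thm. 1.3]. Let $(F',\Delta')$ be a smooth projective snc pair with rational coefficients in $[0,1]$ and $K_{F'}+\Delta'$ pseudo-effective. On an adapted cover, every quotient of a tensor power of the orbifold cotangent bundle has nonnegative degree against the pullback of every movable class.

The passage below from an operator to a symbol on an exceptional divisor also appears, for Kollár components of klt singularities, in [Ki].

Suppose that $X$ is not klt at $x$. Then $x\in\pi(E_i)$ for some $i$, since otherwise $\pi$ would be small over a neighbourhood of $x$, with klt source. Let $Z$ be maximal among the sets $\pi(E_i)$ containing $x$. We show that every differential operator $\delta$ preserves the prime ideal of $Z$, so that $\mathcal O_{X,x}$ is not D-simple.

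This can be checked at the generic point of $Z$. So we may shrink $X$ until $\delta$ is regular, $Z$ is smooth, and every $E_i$ maps onto $Z$. Put $m=d-1-\dim Z\ge1$.

Call an operator *logarithmic* along $E$ if it lies in the algebra generated by functions and by vector fields tangent to $E$. Let $t$ be an equation of $E_i$ at its generic point, and let $g_i\ge0$ be minimal such that $t^{g_i}\delta$ is logarithmic there. Put $G=\sum g_iE_i$.

If $G=0$, then $\delta$ preserves the maximal ideal of $\mathcal O_{Y,E_1}$, and hence the ideal of $Z$. Assume for a contradiction that $G\neq0$.

**Step 1. A negative direction.**

Let $H$ be very ample on $Y$. Cut $Y$ by the pullbacks of $\dim Z$ general hyperplane sections of $X$, and by $m-1$ general members of $|H|$. On the resulting normal surface, $G$ restricts to a nonzero effective divisor contracted by a birational morphism. Its self-intersection is therefore negative. So for some $i$ with $g_i>0$, and some component $F$ of a general fibre of $E_i\to Z$,
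$$G\cdot H^{m-1}\cdot F<0.\tag{4}$$
By adjunction [Ko, Ch. 4], $F$ is normal and $(K_Y+E)|_F=K_F+\Delta_F$. The pair $(F,\Delta_F)$ is log canonical, and $K_F+\Delta_F$ is nef.

**Step 2. A symbol on $F$.**

Near $E_i$, and outside a set of codimension 3 in $Y$, the pair has smooth snc orbifold charts that are étale in codimension one. Indeed, a dlt pair is snc at the generic points of $E_i\cap E_j$. Away from the other components, take the local index one cover of $E_i$. It is plt, so its boundary is a normal Cartier divisor. The cover is smooth at every smooth point of that boundary.

These charts induce an orbifold $\mathcal F$ over an open subset of $F$ whose complement has codimension at least 2. The divisor $\Delta_F$ has coefficient $1-1/r$ where $\mathcal F\to F$ ramifies to order $r$, and coefficient 1 along the other components of $E$. Let $\mathcal T$ be the tangent bundle of $\mathcal F$, logarithmic along those components.

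Let $\delta$ have order at most $n$. On the charts, $\delta$ is regular in codimension one outside $E$. It is therefore a section of the vector bundle $\mathcal O(G)\otimes D^n(\log E)$. Since $g_i>0$ is minimal, its restriction to $E_i$ is nonzero. Hence so is its restriction to the general fibre component $\mathcal F$.

The bundle $D^n(\log E)$ is filtered by the bundles $\operatorname{Sym}^jT(-\log E)$. The restriction $T(-\log E)|_{\mathcal F}$ has a filtration with quotients $\mathcal O\cdot t\partial_t$, $\mathcal T$ and $\mathcal O^{\dim Z}$. So $D^n(\log E)|_{\mathcal F}$ has a filtration whose quotients are symmetric powers of $\mathcal T$. We obtain, for some $l\ge0$,
$$0\ne\sigma\in H^0(\mathcal F,\operatorname{Sym}^l\mathcal T\otimes\mathcal O(G)).$$
If $l=0$, this already contradicts (4).

**Step 3. Semipositivity.**

Let $\nu:F'\to F$ be a log resolution. Let $\Delta'$ be the strict transform of $\Delta_F$ plus the reduced exceptional divisor. Then $K_{F'}+\Delta'$ is pseudo-effective. Choose an adapted cover $\rho$, and $N>0$ with $NG$ Cartier.

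In a ramified coordinate $y=s^r$ we have $\partial_s=ry^{1-1/r}\partial_y$. So over the codimension one points of $F$, the bundle $\mathcal T$ is the orbifold tangent bundle of [CP]. Thus $\sigma^N$ defines a nonzero map
$$(\rho^*\Omega^1(F',\Delta'))^{\otimes lN}\longrightarrow\rho^*\mathcal O_{F'}(\nu^*(NG)+B)$$
for some $\nu$-exceptional divisor $B$.

Apply [CP] to its image and the movable class $(\nu^*H)^{m-1}$. This class has degree zero on $B$, so $G\cdot H^{m-1}\cdot F\ge0$. This contradicts (4). ∎

## 6. Proof of Theorem D

Put
$$A=k[z,w],\qquad f=zw(z^2-w^2),\qquad S=A[x,y],\qquad R=S/(xy-f).$$
Differential operators localize, so we may compute $a_n$ in $R$. Let $q=p^e$.

### Lower bound

We have
$$(xy-f)^{q-1}=\sum_{j=0}^{q-1}(xy)^{q-1-j}f^j.$$
Let $U\subset S$ be spanned by the elements $x^ih$ and $y^ih$ with $h\in A$ and $4i+\deg h<q$. Then
$$\dim U\sim\int_0^{q/4}(q-4i)^2\,di=q^3/12.$$

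For $0\ne g\in U$, we claim that $g(xy-f)^{q-1}\notin(x^q,y^q,z^q,w^q)$. Give $x,y,z,w$ the weights $1,-1,0,0$. By homogeneity and symmetry we may assume $g=x^ih$. The coefficient of $x^{q-1}y^{q-1-i}$ is then $f^ih$, which is nonzero of degree less than $q$. This proves the claim.

As in Fedder's criterion, some $S^q$-linear map $\phi:S\to S^q$ therefore sends $g(xy-f)^{q-1}$ to an element with nonzero constant term. The map $\phi((xy-f)^{q-1}\,\cdot\,)$ descends to an $R^q$-linear endomorphism of $R$.

Such an endomorphism is a differential operator of order at most $3(q-1)$, because the $\partial^{(\alpha)}$ with $\alpha\in\square_q$ form a $K$-basis of $\operatorname{End}_{K^q}(K)$. So $a_{3(q-1)}\ge\dim U$. Since $N_{3(q-1)}\sim9q^3/2$, the upper limit is at least $1/54$.

### Upper bound

**Lemma 6.1.** *Let $L=\sum_{i=0}^bc_i(t)\partial_t^{(i)}$, with $c_i\in k[[t]]$ and $c_b\ne0$. Suppose that $L$ preserves $t^jk[[t]]$, where $b\le j$ and $j+b\le pq$. Then $\operatorname{ord}c_b>b/2-q$.*

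*Proof.* Put $a=b-\operatorname{ord}c_b$. We may assume $a>0$. The coefficient of $t^{s-a}$ in $L(t^s)$ has the form
$$g(s)=\sum_{i\le b}\gamma_i\binom si,\qquad\gamma_b\ne0.$$
This is a nonzero function on $\mathbb N$. It vanishes on the disjoint intervals $[0,a)$ and $[j,j+a)$, both contained in $[0,pq)$.

Choose $0\le r<q$ such that $l\mapsto g(r+ql)$ is nonzero. By Lucas's theorem, this function is a polynomial in $l\bmod p$ of degree at most $b/q<p$. It has at least $2\lfloor a/q\rfloor$ distinct roots. So $2\lfloor a/q\rfloor\le b/q$, which gives $a<b/2+q$. ∎

Let $n=\lfloor pq/3\rfloor$. We claim that every form $h\in A$ of degree $\lambda\ge4q$ lies in $\mathfrak m^{\langle n+1\rangle}$.

The ring
$$R=\bigoplus_{j\ge0}x^jA\ \oplus\ \bigoplus_{j>0}x^{-j}f^jA\ \subset A[x^{\pm1}]$$
is bigraded by the exponent of $x$ and the degree in $A$. If the claim fails, taking a homogeneous component gives a nonzero $\delta\in D^n(R)$ of bidegree $(0,-\lambda)$. On $A[x^{\pm1}]$ it has the form
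$$\delta(x^jg)=x^jL_j(g),\qquad L_j=\sum_{i\le n}\binom jiB_i\qquad(g\in A,\ j\in\mathbb Z),$$
where each $B_i\in D^n(A)$ has degree $-\lambda$.

The $(n+1)$-st finite difference of $j\mapsto L_j$ vanishes. Since $\delta\ne0$, it follows that $L=L_{-j}\neq0$ for some $j$ with $n\le j\le2n$. Since $\delta$ preserves $R$, the operator $L$ preserves $f^jA$.

For some $r$, $L$ induces a nonzero differential operator $\mathcal O_{\mathbb P^1}(r)\to\mathcal O_{\mathbb P^1}(r-\lambda)$, of order $b\le n$. Its symbol is a nonzero section of $\mathcal O_{\mathbb P^1}(2b-\lambda)$. We have $b\le j$ and $j+b\le3n\le pq$, so Lemma 6.1 applies at each of the four zeros of $f$. Hence
$$2b-\lambda>4(b/2-q).$$
This says $\lambda<4q$, a contradiction. The claim follows.

The ideal $\mathfrak m^{\langle n+1\rangle}$ also contains $x^{n+1}$ and $y^{n+1}$. Therefore
$$a_n\le(2n+1)\binom{4q+1}{2}\sim16nq^2.$$
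Since $N_n\sim n^3/6$ and $n\sim pq/3$, the lower limit is at most $864/p^2$. This is less than $1/54$ exactly when $p>216$. ∎

## References

[AE] I. Aberbach, F. Enescu, *Lower bounds for Hilbert–Kunz multiplicities in local rings of fixed dimension*, Michigan Math. J. 57 (2008).

[AL] I. Aberbach, G. Leuschke, *The F-signature and strong F-regularity*, Math. Res. Lett. 10 (2003).

[BJN] H. Brenner, J. Jeffries, L. Núñez-Betancourt, *Quantifying singularities with differential operators*, Adv. Math. 358 (2019); arXiv:1810.04476.

[CDG] E. Chávez-Martínez, D. Duarte, A. Giles Flores, *A higher-order tangent map and a conjecture on the higher Nash blowup of curves*, Math. Z. 297 (2021).

[CP] F. Campana, M. Păun, *Foliations with positive slopes and birational stability of orbifold cotangent bundles*, Publ. Math. IHÉS 129 (2019); arXiv:1508.02456.

[D1] D. Duarte, *Higher Nash blowup on normal toric varieties*, arXiv:1305.5661.

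[D2] D. Duarte, *Computational aspects of the higher Nash blowup*, arXiv:1411.2676.

[DN] D. Duarte, L. Núñez-Betancourt, *Nash blowups in prime characteristic*, Rev. Mat. Iberoam. 38 (2022); arXiv:2001.10491.

[HL] C. Huneke, G. Leuschke, *Two theorems about maximal Cohen–Macaulay modules*, Math. Ann. 324 (2002).

[Ki] D. Kim, *On constructibility of klt type varieties and simple D-module*, arXiv:2610.08334.

[Ko] J. Kollár, *Singularities of the Minimal Model Program*, Cambridge University Press, 2013.

[Ma] D. Mallory, *Bigness of the tangent bundle of del Pezzo surfaces and D-simplicity*, arXiv:2002.11010.

[MW] S. Misra, C. Wong, *Differential powers of monomial ideals in affine semigroup rings*, arXiv:2610.30057.

[No] A. Nobile, *Some properties of the Nash blowing-up*, Pacific J. Math. 60 (1975).

[OX] Y. Odaka, C. Xu, *Log-canonical models of singular pairs and its applications*, Math. Res. Lett. 19 (2012).

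[Re] D. Rees, *Degree functions in local rings*, Proc. Cambridge Philos. Soc. 57 (1961).

[Sa] S. Saoji, *Higher Nash blow-ups and Nobile's theorem*, arXiv:2511.08792.

[Tu] K. Tucker, *F-signature exists*, Invent. Math. 190 (2012).

[WN] D. Witt Nyström, *Transforming metrics on a line bundle to the Okounkov body*, Ann. Sci. Éc. Norm. Supér. 47 (2014).

[Ya] T. Yasuda, *Higher Nash blowups*, Compos. Math. 143 (2007); arXiv:math/0512184.
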